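\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,fullpage}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Gr}{{\rm Gr}}

\begin{document}

\title{The birational type of large representations of reductive groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katsylo conjectured that generically free representations of the same dimension are equivariantly birational. We prove this statement, in all sufficiently large dimensions, for every connected reductive group over an algebraically closed field of positive characteristic. The representations need not be completely reducible. It follows that their fields of invariants are rational as soon as they are stably rational. The main step is to show that a generic stabilizer, which may be nonreduced, acts trivially on a submodule of bounded codimension whenever the center acts by scalars. We also show that the moduli space of quintic threefolds is rational in characteristics two and three.
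\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. Modules are rational and finite-dimensional, and varieties are irreducible. Subgroups, kernels and stabilizers are understood as closed subgroup schemes. If a linear algebraic group $G$ acts on a variety $X$, the {\em generic stabilizer} of $X$ is the stabilizer of its geometric generic point. When it is trivial, $X$ is called {\em generically free}. We write $X\sim Y$ if there is a $G$-equivariant birational map from $X$ to $Y$. The affine space $\A^m$ always carries the trivial action.

By the no-name lemma, any two generically free modules $V$ and $W$ satisfy
\[
V\times\A^{\dim W}\sim V\times W\sim W\times\A^{\dim V}\ .
\]
Hence the stable rationality of the field of invariants $k(V)^G$ depends only on $G$. It is known for many groups (see the survey~\cite{CTS}). Removing the extra variables is an old problem, which has mostly been studied over $\mathbb{C}$. Katsylo and Bogomolov proved the rationality of the fields of invariants of binary forms~\cite{Katsylo84,BK}. B\"ohning and von Bothmer, building on work of Katsylo and Shepherd-Barron, treated plane curves of large degree~\cite{BB}. Ma handled many representations of $SL_2\times SL_2$~\cite{Ma}. For the classical groups, Bogomolov, B\"ohning and von Bothmer bounded the number of extra variables linearly in the rank~\cite{BBB2}. They also proved rationality for large families of representations of the special affine group, by exploiting their reducibility~\cite{BBB1}.

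Vinberg asked, more generally, for the classification of generically free modules up to equivariant birational equivalence. The simplest possible answer is the following one.

\begin{Conjecture}\label{katsylo}(Katsylo~\cite{Katsylo92}, see~\cite[\S1]{RY})
If $V$ and $W$ are generically free $G$-modules of the same dimension, then $V\sim W$.
\end{Conjecture}

This was formulated in characteristic zero, where Katsylo proved it for $SL_2$, $PGL_2$ and the symmetric groups on at most four letters. Reichstein and Youssin~\cite{RY} found counterexamples among finite groups, and singled out connected semisimple groups as an open case. The statement makes sense in any characteristic. We are not aware of an earlier general result on it for reductive groups in characteristic $p$.

In that setting there are additional difficulties. Modules are not completely reducible, and a semisimple group has infinitely many of them in a fixed dimension. Moreover, the Lie algebra may act trivially on nearly all of a large module. This happens for
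\[
W\oplus E^{(1)}\oplus E^{(2)}\oplus\cdots\oplus E^{(r)}\ ,
\]
where $E^{(i)}$ denotes the $i$-th Frobenius twist, and one must also allow for nonsplit extensions of such pieces. Our main result covers all these modules.

\begin{Theorem}\label{mainthm}
Let $G$ be a connected reductive group over $k$ and let $W$ be a generically free $G$-module. There is an integer $D$ such that every generically free $G$-module $V$ with $\dim V\ge D$ satisfies
\[
V\sim W\times\A^{\dim V-\dim W}\ .
\]
In particular, Conjecture~\ref{katsylo} holds for $G$ in all dimensions at least $D$.
\end{Theorem}

Taking invariants gives the next statement.

\begin{Corollary}\label{ratcor}
If $k(W)^G$ is stably rational, then $k(V)^G$ is rational for every generically free $G$-module $V$ of sufficiently large dimension.
\end{Corollary}

The hypothesis holds for groups which are special in the sense of Serre, such as $GL_n$, $SL_n$ and $Sp_{2n}$. It also holds for $PGL_n$ with $n\le5$, by work of Procesi~\cite{Procesi}, Formanek~\cite{Formanek} and Belmans~\cite{Belmans}.

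In \S2 we give two criteria for the conclusion of Theorem~\ref{mainthm}. In \S3 we collect consequences of Steinberg's tensor product theorem. The core of the argument is Proposition~\ref{control} in \S4, on generic stabilizers, after which we prove the theorem. Much more precise information on generic stabilizers of simple modules is due to Guralnick and Lawther~\cite{GL}, and the Lie algebras of generic stabilizers were studied by Garibaldi and Guralnick~\cite{GG}. Here we need arbitrary modules and infinitesimal subgroups of arbitrary height. We control these by using the fact that group schemes are local complete intersections. In \S5 we give applications to simple modules and to moduli of hypersurfaces. In \S6 we describe the limits of the method.

\section{Reduction to a statement about generic stabilizers}

Let $g=\dim G$, which we may assume positive, and let $e=\dim W$. Call a module $V$ {\em standard} if $V\sim W\times\A^{\dim V-e}$. We will use three known facts, valid for any smooth connected affine group of dimension at most $g$.

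\smallskip
\noindent{\bf (A) The no-name lemma.} If the generic stabilizer of $X$ acts trivially on the fiber of an equivariant vector bundle, then the bundle has a basis of invariant sections over a dense stable open subset. Indeed, after shrinking $X$ the stabilizers form a flat family. Then $[X/G]$ is a gerbe over an algebraic space~\cite{Stacks}, to which the bundle descends. If $X$ is generically free, a dense open subset of $X$ is a $G$-torsor. In that case equivariant affine bundles and torsors under split tori also descend, and so are generically trivial.

\smallskip
\noindent{\bf (B) The dimension count}, which goes back to~\cite{AVE}. The generic point of $X$ is not fixed by any group element whose fixed locus has codimension greater than $g$. The same holds for elements of the Lie algebra and their zero loci. One sees this by projecting the incidence variety to $X$.

\smallskip
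\noindent{\bf (C) Subgroups.} A subgroup $H$ over an algebraically closed field is a local complete intersection~\cite[III, \S3.6]{DG}. It is generated by its identity component $H^\circ$ and its points.

\smallskip
Put $K=k(W)^G$. For a $G$-variety $Y$, let $Y_K$ be its twist by the $G$-torsor over $K$ defined by $W$. If $Y_K$ is $K$-rational, then $Y\times W\sim W\times\A^{\dim Y}$. If $Y$ is generically free, then $Y\times\A^e\sim Y\times W$ by (A). Therefore
\begin{equation}\label{exchange}
V\sim Y\times\A^e,\quad Y\ \text{generically free},\quad Y_K\ \text{rational}
\quad\Longrightarrow\quad V\ \text{standard}\ .
\end{equation}

\begin{Proposition}\label{redundant}
Work over any algebraically closed field. Let $H$ be a subgroup of a smooth affine group of dimension at most $g$, acting by affine transformations on affine spaces $A_0,\ldots,A_g$. Let $H'$ be the stabilizer of the geometric generic point $(a_0,\ldots,a_g)$ of their product. Then $H'^{\circ}$ acts trivially on some $A_i$. Also, each point of $H'$ has trivial linear part on some $A_i$.
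\end{Proposition}

\noindent{\bf Proof:}
Let $H_i\subset H$ be the stabilizer of $a_i$. In the local ring of the ambient group at the identity, the ideal of $H'$ is the sum of the ideals of the $H_i$. By (C) it has at most $g$ generators. By Nakayama's Lemma one of the $g+1$ summands, say that of $H_0$, can be omitted. Thus $H'^{\circ}=(H_1\cap\cdots\cap H_g)^\circ$.

This group is defined over the algebraic closure of the field generated by $a_1,\ldots,a_g$, and so is its fixed subscheme in $A_0$. That subscheme contains $a_0$, which is generic over the same field. Hence it is all of $A_0$. The second assertion follows from the count in (B).
\qed

\begin{Proposition}\label{fibration}
Let $V$ be generically free and let $X$ be a $G$-variety. Let $\mathcal{A}\subset X\times V$ be a $G$-stable affine subbundle such that $\mathcal{A}\to V$ is birational. Suppose that its bundle of directions is a direct sum $E_1\oplus\cdots\oplus E_t$ of nonzero $G$-subbundles, with $t\ge e+2g+2$. If the generic stabilizer of $X$ has the same kernel on all the $E_i$, then $V$ is standard.
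\end{Proposition}

\noindent{\bf Proof:}
Put $E'=E_{g+2}\oplus\cdots\oplus E_t$ and $X'=\mathcal{A}/E'$. The fibers of $X'\to X$ are products of $g+1$ affine spaces. By Proposition~\ref{redundant} and the hypothesis on kernels, the generic stabilizer $H'$ of $X'$ acts trivially on every $E_i$. By (A), after shrinking $X'$, the map $\mathcal{A}\to X'$ is a torsor under an action of $\Ga^m$ which commutes with $G$. Here $m\ge e+g+1$.

The group $H'$ acts on the generic fiber through a homomorphism $\tau:H'\to\Ga^m$. Its kernel is trivial because $V$ is generically free. The nonzero points of $\tau(H')$ and of its Lie algebra define a subset of $\PP^{m-1}$ whose closure has dimension at most $g$. So a general linear subspace $L$ of dimension $e$ has trivial scheme-theoretic intersection with $\tau(H')$. We can take $L$ defined over $k$, since the $k$-points of a Grassmannian remain dense after field extension.

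The variety $Y=\mathcal{A}/L$ has generic stabilizer $\tau^{-1}(L)=1$. By (A), $V\sim Y\times\A^e$.

Finally, $V_K$ is a vector space, and the fibers of $V_K\dashrightarrow Y_K$ are open subsets of affine subspaces of dimension $e$. Take a general $K$-point $v$ and an affine $K$-subspace $P$ through $v$ which is complementary to the fiber. The map $P\dashrightarrow Y_K$ is \'etale at $v$. Near $v$ its fibers are transverse intersections of affine subspaces, hence single points. It is thus birational, and (\ref{exchange}) applies.
\qed

\medskip
Let $l$ be the number of simple factors of $G$. The next criterion disposes of the center.

\begin{Proposition}\label{summands}
Let $V$ be generically free. Suppose that $V$ is a direct sum of at least $2^l(e+3g+1)$ nonzero submodules, on each of which $Z(G)$ acts by scalars. Then $V$ is standard.
\end{Proposition}

\noindent{\bf Proof:}
Mark $e+3g+1$ summands on which exactly the same simple factors act trivially, and let $G'$ be the product of these factors. At most $g$ summands of $V$ suffice to make the Lie algebra of the generic stabilizer zero. Avoiding these, choose marked summands $U_1,\ldots,U_m$ with $m=e+g$. Let $X$ be the sum of all the other summands of $V$.

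The generic stabilizer $H$ of $X$ is \'etale. A point of $G$ outside $Z(G)G'$ acts nontrivially on every marked summand, and $X$ contains more than $g$ of them. Hence $H\subset Z(G)G'$ by (B). So $H$ acts on the $U_i$ by scalars, and the resulting map $H\to\Gm^m$ is injective since $V$ is generically free.

Choose one weight in each $U_i$. The image of $H$ lies in the corresponding image $T_0\subset\Gm^m$ of a maximal torus. As $T_0$ is a direct factor of dimension at most $g$, there is a subtorus $T_1$ of dimension $e$ with $T_0\cap T_1=1$. Then
\[
Y=\Big(X\times\prod_{i=1}^m(U_i\setminus\{0\})\Big)\Big/T_1
\]
is generically free, and $V\sim Y\times\A^e$ by (A). The twist $Y_K$ is birational to the quotient of a vector space by a diagonal action of a split torus. Its function field is generated by independent Laurent monomials, so (\ref{exchange}) applies.
\qed

\section{Some consequences of Steinberg's tensor product theorem}

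Choose a central isogeny
\[
\Gamma=\Gamma^1\times\cdots\times\Gamma^l\times Z\longrightarrow G\ ,
\]
where $Z$ is a torus and each $\Gamma^j$ is simple and simply connected. Let $\Lambda_j$ be the weight lattice of $\Gamma^j$ and let $Z_j$ be the group of points of its center. Denote by $\Gamma^j_r$ its $r$-th Frobenius kernel. We set $\Gamma^j_0=1$, $\Gamma^j_\infty=\Gamma^j$ and $p^\infty\Lambda_j=0$.

By Steinberg's theorem~\cite[II.3.17]{Jantzen}, a simple $\Gamma$-module is the tensor product of a character of $Z$ and of modules $L^{(r)}$, at most one for each pair $(j,r)$, where $L$ is a nontrivial simple $\Gamma^j$-module with $p$-restricted highest weight. We call these factors the {\em digits} of the module. There are finitely many possible $L$. Hence the dimension of a simple module is bounded if and only if its number of digits is. A subgroup which acts by scalars on a tensor product does so on each factor.

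The constants in this section depend only on $\Gamma$ and $p$. Subgroups may be defined over any algebraically closed extension of $k$.

\begin{Proposition}\label{digits}
There is a constant $c$ with the following properties, for any subgroup $H\subset\Gamma$.
\begin{enumerate}
\item If $H$ acts trivially on a module which has a $\Gamma^j$-weight outside $p^r\Lambda_j$, with $r$ finite, then the projection of $H$ to $\Gamma^j$ lies in $Z_j\Gamma^j_{r+c}$.
\item If $H$ acts by a scalar character $\chi$ on a tensor product $B$ of digits, then it acts by $\chi$ on some nonzero $\Gamma$-module $B_0$ of dimension at most $c$.
\end{enumerate}
\end{Proposition}

\noindent{\bf Proof:}
In (1), some composition factor has a $\Gamma^j$-digit $L^{(s)}$ with $s<r$, and $H$ acts on it by scalars. The kernel of $\Gamma^j\to PGL(L)$ is finite and normal. It therefore lies in $Z_j\Gamma^j_c$, for a constant $c$ which serves for all $L$. Now pull back by the $s$-th power of Frobenius.

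In (2), let $B_i$ be the digits. The image of $H$ in $\prod GL(B_i)$ is central in the image of $\Gamma$. The latter is semisimple of rank at most $g$, so its center has order at most $2^g$. Thus the characters of $H$ on the $B_i$ lie in a group of order at most $2^g$. Among any $2^g$ of them, some nonempty subfamily has trivial product. Deleting such subfamilies leaves fewer than $2^g$ digits, and we take their tensor product for $B_0$.
\qed

\medskip
The next statement is the degree one case of a digit bound of Parshall, Scott and Stewart~\cite{PSS}. For fixed $p$ it has a short proof, which we include.

\begin{Proposition}\label{ext}
If $S,S'$ are simple and $\Ext^1_\Gamma(S',S)\ne0$, then all but a bounded number of their digits coincide.
\end{Proposition}

\noindent{\bf Proof:}
By the K\"unneth formula we may assume that $\Gamma$ is simple. Write $S'=L(\lambda_0+p\lambda)$ and $S=L(\mu_0+p\mu)$ with $\lambda_0,\mu_0$ restricted. Put
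\[
E=\Ext^1_{\Gamma_1}(L(\lambda_0),L(\mu_0))^{(-1)}\ ,
\]
which belongs to a finite list of modules. The inflation-restriction sequence for $\Gamma_1$ leaves two possibilities. The first is that $\lambda_0=\mu_0$ and $\Ext^1_\Gamma(L(\lambda),L(\mu))\ne0$. In that case we discard the common lowest digit and start again. This stops, because $\Ext^1_\Gamma(k,k)=0$. So we may assume the second possibility,
\[
\Hom_\Gamma(L(\lambda),E\otimes L(\mu))\ne0\ .
\]

Fix $s$ such that, for every $E$ in the list, no two distinct weights of $E$ are congruent modulo $p^s\Lambda$. Write $\lambda=a+p^sa'$ and $\mu=b+p^sb'$ with $a,b$ being $p^s$-restricted. The last space equals
\[
\Hom_\Gamma\big(L(a')^{(s)},F\otimes L(b')^{(s)}\big)\ ,\qquad
F=\Hom_{\Gamma_s}(L(a),E\otimes L(b))\ .
\]
Let $v_a,v_b$ be highest weight vectors, and let $U^+$ be the unipotent radical of the positive Borel subgroup. The vector $v_a$ generates $L(a)$ under $\Gamma_s$, and $v_b$ spans the $U^+_s$-invariants of $L(b)$~\cite[II.3]{Jantzen}. For $0\ne\phi\in F$, the tensor $\phi(v_a)$ is thus a nonzero $U^+_s$-map $E^*\to L(b)$, whose image must contain $v_b$.

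Taking the coefficient of $v_b$ in $\phi(v_a)$ therefore embeds $F$ in $E$, with a constant shift of weights. The weights of $F$ lie in $p^s\Lambda$, so by the choice of $s$ there is only one. Hence $F$ is a trivial module and $a'=b'$.
\qed

\medskip
We also need the following degeneration. A nonscalar $n\times n$ matrix has, in a suitable basis, its $(1,n)$ entry equal to $1$. Conjugate it by ${\rm diag}(t,1,\ldots,1,t^{-1})$, multiply by $t^{-2}$, and let $t$ tend to $\infty$. The limit is a nilpotent matrix of rank one.

\begin{Proposition}\label{grass}
Let $B$ be a $\Gamma$-module and suppose that $\min(a,\dim B-a)>g$. Then the generic stabilizer of the Grassmannian $\Gr(a,B)$ acts on $B$ by scalars.
\end{Proposition}

\noindent{\bf Proof:}
A subspace which is stable under a nilpotent endomorphism of rank one either lies in its kernel or contains its image. These conditions have codimensions $a$ and $\dim B-a$. By the above degeneration and semicontinuity, the subspaces stable under any nonscalar endomorphism form a locus of codimension greater than $g$. Apply (B) to the points and to the Lie algebra of the image of $\Gamma$ in $PGL(B)$.
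\qed

\section{Generic stabilizers of large modules}

Let $V$ be a $\Gamma$-module. For a normal subgroup $N$, let $[N,V]$ be the annihilator of $(V^*)^N$. It is the smallest submodule such that $N$ acts trivially on the quotient. Put
\[
\rho(N)=\dim V/V^N+\dim\,[N,V]\ .
\]
Clearly $\rho(NN')\le\rho(N)+\rho(N')$. For $0\le r\le\infty$, let $b_j(r)$ be the number of $\Gamma^j$-weights of $V$ outside $p^r\Lambda_j$, counted with multiplicity. This function is nondecreasing, vanishes at $0$, and equals $b_j(\infty)$ for large $r$.

\begin{Proposition}\label{weights}
For $0\le r\le\infty$ one has
\begin{equation}\label{rhob}
b_j(r)\le\rho(\Gamma^j_r)\le2(g+1)\,b_j(r+1)\ .
\end{equation}
If a point $h$ of $\Gamma$ has a noncentral component in $\Gamma^j$, then
\begin{equation}\label{rankh}
b_j(\infty)\le4g\ {\rm rank}_V(h-1)\ .
\end{equation}
\end{Proposition}

\noindent{\bf Proof:}
The weights of $\Gamma^j_r$-invariant vectors lie in $p^r\Lambda_j$, which gives the first inequality.

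Write $V=V'\oplus V''$, where $V'$ is the sum of the weight spaces with weights in $p^{r+1}\Lambda_j$ and $V''$ is the sum of the others. A vector of $V'$ is $\Gamma^j_r$-invariant if it is killed by the divided powers $e_\alpha^{(p^i)}$, for all roots $\alpha$ of $\Gamma^j$ and all $i<r$. Since $\langle\alpha,\alpha^\vee\rangle=2$, we have $\alpha\notin p^2\Lambda_j$. So for fixed $\alpha$ the classes of the $p^i\alpha$ modulo $p^{r+1}\Lambda_j$ are nonzero and distinct. The common kernel of these operators on $V'$ is therefore the kernel of the single map
\[
\sum_{i<r}e_\alpha^{(p^i)}:V'\longrightarrow V''\ .
\]
There are at most $g$ roots, so the invariants have codimension at most $(g+1)b_j(r+1)$ in $V$. The same argument for $V^*$ completes the proof of (\ref{rhob}).

The commutators $xhx^{-1}h^{-1}$, with $x\in\Gamma^j$, form an irreducible set containing $1$. They generate a nontrivial connected normal subgroup of $\Gamma^j$, which must be $\Gamma^j$. Products of $g$ of them are then dense, and every point $y$ of $\Gamma^j$ is a product of $2g$ of them. Hence ${\rm rank}(y-1)\le4g\,{\rm rank}(h-1)$. A general point $y$ of the maximal torus gives (\ref{rankh}).
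\qed

\medskip
In the rest of this section we argue with sequences of modules, indexed by the positive integers, and we fix a nonprincipal ultrafilter on the indices. Submodules, subgroups and integers may depend on the index, which is suppressed. An assertion is meant to hold on a set of indices belonging to the ultrafilter. An integer is {\em bounded} if it is less than some constant in this sense, and {\em unbounded} otherwise. We apply the same words to modules, according to their dimension. A normal subgroup $N$ is {\em small} if $\rho(N)$ is bounded.

\begin{Proposition}\label{control}
Let $V$ be an unbounded $\Gamma$-module on which the center acts by scalars. There is a submodule $V_0$ of bounded codimension such that, for every bounded submodule $M\subset V_0$, the generic stabilizer of $V/M$ acts trivially on $V_0$.
\end{Proposition}

\noindent{\bf Proof:}
Replacing $Z$ by its image, we may assume that $Z$ acts faithfully.

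\smallskip
\noindent{\em Step 1: a small subgroup $N^j$ in each factor.} We distinguish three types of indices $j$.

Type I: $b_j(\infty)$ is bounded. Put $N^j=\Gamma^j$.

Type II: for some $r$, the number $b_j(r)$ is bounded and $b_j(r+1)$ is not. Put $N^j=\Gamma^j_{\max(r-1,0)}$.

Type III: neither condition holds. Let $r_0=0$, and for $0\le i\le g$ let $r_{i+1}$ be the least integer such that
\begin{equation}\label{gap}
b_j(r_{i+1})>\rho(\Gamma^j_{r_i})\ .
\end{equation}
Suppose inductively that the right side is bounded. Then $r_{i+1}$ exists because $b_j(\infty)$ is unbounded, and $r_{i+1}>r_i$ by (\ref{rhob}). The number $b_j(r_{i+1}-1)$ is bounded. Since $j$ is not of type II, so is $b_j(r_{i+1}+s)$ for each constant $s$. By (\ref{rhob}) the induction continues. Put $N^j=\Gamma^j_{r_{g+1}+c}$, with $c$ as in Proposition~\ref{digits}.

In all three cases $N^j$ is small by (\ref{rhob}). Define the normal subgroups
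\[
N=\prod_jN^j\quad\subset\quad
N^+=Z\times\prod_{j\ {\rm of\ type\ I,II}}\Gamma^j\times\prod_{j\ {\rm of\ type\ III}}N^j\ .
\]

\smallskip
\noindent{\em Step 2: if $M\subset V^N$ is a submodule and $H$ is the generic stabilizer of $V/M$, then $H^\circ\subset N^+$.} Fix $j$ of type III, and put
\[
I_i=V^{\Gamma^j_{r_i}}\ ,\qquad C_i=[\Gamma^j_{r_i},V]\ .
\]
The submodules $I_i$ decrease and the $C_i$ increase. For $0\le i\le g$ let
\[
M_i=I_i\cap C_{i+1}\ ,\qquad Q_i=V/(C_i+I_{i+1})\ ,
\]
and let $\overline M_i$ be the image of $M_i$ in $Q_i$. If $i'<i$ then $M_{i'}\subset C_i$, while if $i'>i$ then $M_{i'}\subset I_{i+1}$. So the image $\overline V$ of $V$ in $Q_0\oplus\cdots\oplus Q_g$ contains $\overline M_0\oplus\cdots\oplus\overline M_g$.

Now count the weights outside $p^{r_{i+1}}\Lambda_j$. All of them occur in $C_{i+1}$, and none in $I_{i+1}$. Hence the number which occur in $\overline M_i$ is at least
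\[
b_j(r_{i+1})-\dim V/I_i-\dim C_i\ ,
\]
and this is positive by (\ref{gap}).

Apply Proposition~\ref{redundant} to the generic fiber of $\overline V\to\overline V/\bigoplus_i\overline M_i$. It shows that the identity component of the generic stabilizer of $\overline V$ acts trivially on some $\overline M_i$. By Proposition~\ref{digits}(1) and connectedness, its projection to $\Gamma^j$ lies in $N^j$. Since $M\subset I_{g+1}$, the module $\overline V$ is a quotient of $V/M$, and the same conclusion holds for $H^\circ$.

\smallskip
\noindent{\em Step 3: the choice of $V_0$.} Let $N'$ be a small normal subgroup of $\Gamma$ with $N\subset N'\subset N^+$. As $V^{N'}\ne0$, we have $N'\cap Z=1$. If $j$ is of type II, with $r$ as in Step 1, then $V^{N'}$ has a weight outside $p^{r+1}\Lambda_j$. So the projection of $N'$ to $\Gamma^j$ lies in $Z_j\Gamma^j_{r+1+c}$.

It follows that $N'/N$ is finite, and that its order is less than a constant independent of $N'$. Choose $N'$ for which this order is maximal, and put $V_0=V^{N'}$. From now on $M\subset V_0$ is a bounded submodule and $H$ is the generic stabilizer of $V/M$.

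\smallskip
\noindent{\em Step 4: $H^\circ\subset N'$.} By Step 2, the image of $H^\circ$ in $\Gamma/N'$ lies in $N^+/N'$. It fixes the generic point of $Q=V/(M+[N',V])$. Suppose that this image is nontrivial. Being connected, it has a nonzero Lie algebra. By (B) there is then a nonzero $x\in{\rm Lie}(N^+/N')$ of rank at most $g$ on $Q$. These conditions are defined over $k$, so we may take $x$ defined over $k$.

The rank of $x$ is bounded on $V/[N',V]$, hence on its dual $(V^*)^{N'}$. It is also bounded on $V^{N'}$, which maps to $V/[N',V]$ with bounded kernel. The span of the $\Gamma$-conjugates of $x$ has a basis made of at most $g$ conjugates. Their common kernels
\[
R\subset V^{N'}\ ,\qquad R'\subset(V^*)^{N'}
\]
are thus submodules of bounded codimension.

The kernel $N''$ of $N^+$ on $R\oplus R'$ is normal in $\Gamma$, is small, and contains $N'$. But $x\in{\rm Lie}(N''/N')$, which contradicts the maximality of $N'$.

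\smallskip
\noindent{\em Step 5: the points of $H$.} By (B), every point $h$ of $H$ satisfies ${\rm rank}_V(h-1)\le g+\dim M$. By (\ref{rankh}), its components of types II and III are central. So $h$ is the product of a central point and a point of $N$, and it acts on $V_0$ by a scalar. This scalar is $1$ since $V_0$ is unbounded. With Step 4 and (C), this proves the proposition.
\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{mainthm}:}
Otherwise there is a sequence of generically free modules $V$, with dimensions tending to infinity, none of which is standard. Decompose $V$ according to the characters of the diagonalizable group $Z(G)$. By Proposition~\ref{summands} the number of nonzero summands is bounded, so one summand $U$ is unbounded. Put $t=e+2g+2$. In each of the cases below we verify the hypotheses of Proposition~\ref{fibration}, which is a contradiction.

\smallskip
\noindent{\em Case 1: $U$ has no unbounded simple submodule.} Let $U_0\subset U$ be given by Proposition~\ref{control}. Suppose that $M\subset U_0$ is a bounded submodule, and let $S$ be a simple submodule of $U_0/M$. If $S$ were unbounded, Proposition~\ref{ext} would give $\Ext^1_\Gamma(S,M)=0$, and $S$ would embed in $U$. So $S$ is bounded.

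Starting from $0$ and repeating this $t$ times, we obtain a bounded submodule $M\subset U_0$ with $\dim M\ge t$. The generic stabilizer of $X=V/M$ acts trivially on $M$. By (A), the bundle of directions of $V\to X$ is generically a sum of at least $t$ trivial line bundles. Proposition~\ref{fibration} applies.

\smallskip
\noindent{\em Case 2: $U$ has an unbounded simple submodule $S$.} We first construct a factorization $S=A\otimes B$, with $B$ a product of digits, and an affine subbundle $\mathcal{A}\subset X\times V$ birational to $V$, with the following properties.
\begin{itemize}
\item The directions of $\mathcal{A}$ are $A\otimes\mathcal{K}$, where $\mathcal{K}\subset X\times B$ is a $\Gamma$-subbundle of unbounded rank.
\item The generic stabilizer $H\subset\Gamma$ of $X$ acts on $B$ by a scalar character $\chi$.
\end{itemize}

Suppose that $S$ is not a direct summand of $U$. Then $\Ext^1_\Gamma(S',S)\ne0$ for some composition factor $S'$ of $U/S$. Let $B$ be the product of the digits common to $S$ and $S'$. It is unbounded by Proposition~\ref{ext}, and so is $S'$. Apply Proposition~\ref{control} to $U/S$, with $M=0$. The generic stabilizer of $U/S$ acts trivially on a submodule of bounded codimension, hence on $S'$. It thus acts by scalars on $B$. Take $X=V/S$, $\mathcal{A}=V$ and $\mathcal{K}=X\times B$.

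Suppose instead that $S$ is a direct summand, so that $V=V'\oplus S$. Divide its digits so that $S=A\otimes B$, with $a=\dim A$ unbounded and $\dim B\ge2a$. A general element of $S=\Hom(A^*,B)$ is injective. Sending it to its image is a classical fibration, used for rationality questions in~\cite[\S2.1]{Ma}. Take $X=V'\times\Gr(a,B)$, let $\mathcal{K}$ be the tautological bundle, and let $\mathcal{A}$ have fibers $v'+A\otimes\mathcal{K}$. The second property holds by Proposition~\ref{grass}.

In both situations, Proposition~\ref{digits}(2) provides a nonzero bounded module $B_0$ on which $H$ acts by $\chi$. Then $H$ acts trivially on the fibers of $\Hom(B_0^{\oplus t},\mathcal{K})$ and $\Hom(\mathcal{K},B_0^{\oplus t})$. By (A) these bundles have invariant sections $\phi$ and $\psi$ such that $\psi\phi$ is the identity at one point. After shrinking $X$ we get
\[
\mathcal{K}\simeq B_0^{\oplus t}\oplus\mathcal{K}'\ ,\qquad\mathcal{K}'\ne0\ .
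\]
So $A\otimes\mathcal{K}$ is a sum of $t+1$ nonzero $\Gamma$-subbundles. On each of them $H$ acts by a multiple of $A\otimes\chi$, hence with the same kernel. The kernel of $\Gamma\to G$ acts trivially on $X$ and $\mathcal{A}$, so these are $G$-subbundles. Proposition~\ref{fibration} applies again.
\qed

\section{Explicit examples}

\begin{Corollary}
Let $n\in\{2,3,5\}$. For every simple $SL_n$-module $V$ of sufficiently large dimension, the field $k(V)^{SL_n}$ is rational.
\end{Corollary}

\noindent{\bf Proof:}
For an unbounded simple module, Proposition~\ref{control} forces $V_0=V$. So the image of $SL_n$ in $GL(V)$ acts generically freely once $\dim V$ is large. This image is isomorphic to $SL_n$ or $PGL_n$, and Corollary~\ref{ratcor} applies to both.
\qed

\begin{Corollary}
Fix $n\ge2$. For $d$ sufficiently large, the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}_k$ is rational if $\gcd(n,d)=1$, and also if $n\le5$ and $n$ divides $d$. In particular, this covers all large degrees in $\PP^4$.
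\end{Corollary}

\noindent{\bf Proof:}
The function field is $k(V)^G$, where $V=S^dk^n$ and $G=GL_n/\mu_d$. Up to isomorphism, $G$ depends only on $d$ modulo $n$. In the coprime case it is an extension of $\Gm$ by $SL_n$, hence special. If $n$ divides $d$, it is $PGL_n\times\Gm$.

It remains to check generic freeness, for which we use (B). Nontrivial scalars have no nonzero fixed vector. For noncentral points $h$, the rank of $h-1$ tends to infinity with $d$ by (\ref{rankh}). A nonscalar element of ${\rm Lie}(G)$ acts as the derivation attached to a nonscalar matrix, plus a scalar. By the degeneration of \S3, its rank is at least that of $x_1\partial/\partial x_n$. The latter is the number of monomials whose exponent of $x_n$ is prime to $p$, which also tends to infinity.
\qed

\medskip
For a given module the ranks can be computed by hand, and one can then reach small degrees.

\begin{Proposition}
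If $p=2$ or $p=3$, the moduli space of quintic threefolds is rational.
\end{Proposition}

\noindent{\bf Proof:}
Let $E=k^5$, $V=S^5E$ and $G=PGL_5\times\Gm$. Let $I$ be the ideal $(x_1^p,\ldots,x_5^p)$. Put $M=I^2\cap V$ if $p=2$, and $M=I\cap V$ if $p=3$. In both cases $\dim M=75$, and $Q=V/M$ has dimension $51$. We claim that $Q$ is generically free.

Let $P$ be the natural module of the group $SL_2$ acting on $x_1,x_2$. For $p=3$,
\[
Q=(S^2P)^{\oplus7}\oplus P^{\oplus12}\oplus k^{6}\ .
\]
For $p=2$, the module $Q$ contains
\[
E^{(1)}\otimes\Lambda^3E=(P^{(1)}\otimes P)^{\oplus3}\oplus(P^{(1)})^{\oplus4}\oplus P^{\oplus9}\oplus k^{12}\ .
\]
All these summands can be taken stable under the diagonal torus.

A nontrivial subgroup either has a point $h$ of prime order $\ell$, or has a nonzero element $x$ in its Lie algebra with $x^{[p]}\in\{0,x\}$. The conjugacy classes of such elements are defined over $k$. It thus suffices to check that each class has dimension less than the rank of $h-1$, or of $x$, on $Q$. This is clear for central elements.

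A noncentral $x$ degenerates to a root vector, and a unipotent $h$ degenerates to a transvection. A noncentral semisimple $h$ may be taken diagonal, with the ratio of its first two eigenvalues of order $\ell$. The above decompositions then give the following bounds.
\[
\begin{array}{l|cccc|cccc}
 & \multicolumn{4}{c|}{p=2} & \multicolumn{4}{c}{p=3}\\
 & x & \ell=2 & \ell=3 & \ell\ge5 & x & \ell=2 & \ell=3 & \ell\ge5\\
\hline
\text{rank at least} & 15 & 19 & 19 & 22 & 26 & 19 & 26 & 26\\
\text{class dimension at most} & 12 & 12 & 16 & 20 & 20 & 12 & 20 & 20
\end{array}
\]
This proves the claim.

Let $W$ be the sum of two copies of the space of $5\times5$ matrices, acted on by conjugation, and of a line of weight one for $\Gm$. It is generically free of dimension $51$. Three applications of (A) give
\[
V\sim Q\times\A^{75}\sim Q\times W\times\A^{24}\sim W\times\A^{75}\ .
\]
The field $k(W)^G$ is the center of the generic division algebra of degree $5$. By the theorem of Belmans~\cite{Belmans}, it is rational over any field.
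\qed

\section{What the argument leaves open}

Theorem~\ref{mainthm} is a statement about large dimensions, and we do not prove Conjecture~\ref{katsylo} below the threshold $D$. The proof, as written, gives no value for $D$. That threshold depends on $p$ in an essential way for our method, since we use that a large simple module has many digits. For the same reason the argument says nothing about characteristic zero. Finally, we do not decide for which groups $k(W)^G$ is stably rational. Corollary~\ref{ratcor} shows that, for large generically free modules, this is the only remaining obstruction to rationality.

\end{document}
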